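# The exponent in the grid minor theorem is 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of treewidth at least $g^2\exp(O(\sqrt{\log g\,\log\log g}))$ contains the $g\times g$ grid as a minor. The best previous bound was $g^6\operatorname{polylog}g$, and the exponent 2 is optimal. As a consequence, we determine the Erdős–Pósa function of grid minors up to a subpolynomial factor, uniformly in the size of the grid and the number of copies.

## 1. Introduction

Let $f(g)$ be the least integer such that every graph of treewidth at least $f(g)$ has a $g\times g$ grid minor. Robertson and Seymour [19] proved that $f(g)$ is finite, and deduced that planar minors have the Erdős–Pósa property. Robertson, Seymour and Thomas [21] showed that $f(g)=\Omega(g^2\log g)$ and suggested that this might be the true order. Demaine, Hajiaghayi and Kawarabayashi [11] conjectured instead that $f(g)=\Theta(g^3)$.

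Chekuri and Chuzhoy [7] gave the first polynomial bound, $f(g)\le g^{98}\operatorname{polylog}g$. The exponent was lowered to 36 and then 19 by Chuzhoy [9], to 9 by Chuzhoy and Tan [10], to 8 in [2], and most recently to 6 by Hajiaghayi [14]. We determine it.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $g\ge4$,*
$$f(g)\le g^2\exp\!\big(C\sqrt{\log g\,\log\log g}\,\big).$$
*In particular, $f(g)=g^{2+o(1)}$.*

This confirms the suggestion of [21] up to a factor $g^{o(1)}$ and disproves the conjecture of [11]. Whether $f(g)=O(g^2\log g)$ remains open.

For a fixed planar graph $H$, the Erdős–Pósa property holds with bounding function $O(k\log k)$. Aboulker et al. [1] conjectured this and proved it for wheels. Cames van Batenburg et al. [4] proved it in general, with no effective bound on the dependence on $H$. Chekuri and Chuzhoy [5, 7] obtained the bound $|V(H)|^{O(1)}k\operatorname{polylog}k$. Theorem 1 gives the optimal exponents of both parameters for grids.

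**Corollary 2.** *Let $H$ be a connected minor of the $g\times g$ grid. Every graph has either $k$ disjoint $H$-models or a set of at most $(kg^2)^{1+o(1)}$ vertices meeting all $H$-models, where $o(1)\to0$ as $kg^2\to\infty$. If $H$ is the grid itself, then $(k-1)g^2$ vertices may be necessary.*

### The main dichotomy

A set $T$ of vertices is *node-well-linked* if any two disjoint subsets of $T$ of equal size $p$ are joined by $p$ disjoint paths. A *$T$-rooted $s$-grid* is a model of the $s\times s$ grid in which every branch set of the first row meets $T$. A set $Z$ is *universal* in $G$ if every graph on vertex set $Z$ with maximum degree at most 5 has a model in $G$ in which each $z\in Z$ lies in its own branch set.

**Theorem 3.** *There is a function $K=K(N)=\exp(O(\sqrt{\log N\log\log N}))$ with the following property. Let $G$ be a subcubic graph on at most $N$ vertices, let $T$ be a node-well-linked set of size $k$, let $s\ge1$ be an integer, and put $r=\lfloor k/(sK)\rfloor$. Then at least one of the following holds.*

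* **(G)** *$G$ contains $r$ disjoint $T$-rooted $s$-grids.*
* **(U)** *Every set of at most $r$ vertices of $T$ is universal in $G$.*

To prove Theorem 1 we use both outcomes together, at the scale $s$ where (G) stops holding. Outcome (G) at scale $s$ supplies square tiles of side about $s$. Outcome (U) at scale $2s$ supplies about $k/s$ freely prescribed connections. Sewing a $g\times g$ grid from these tiles takes about $g^2/s$ connections, so $s$ cancels.

To prove Theorem 3 we partition the graph into successively larger cells. A large cell either contains rooted grids (Section 5) or contains an expander minor, which we call a router. Paths can cross inside a cell with a router (Sections 3 and 4). Random paths through small cells and cells with routers therefore produce a router in the next larger cell (Section 6). The estimate for collisions inside a cell does not depend on how its router was built. For this reason each level of the hierarchy costs only a polylogarithmic factor.

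Dichotomies between grids and routing structures were used in [10, 14]. Our hierarchy adapts the expander hierarchy of Goranci, Räcke, Saranurak and Tan [12]. A routing hierarchy also appears in [14], in a different role. Other borrowed ideas are credited where they are used.

## 2. Preliminaries

Logarithms are binary, and "disjoint" means vertex-disjoint. For a vertex set $U$ of a graph $J$, let $\delta(U)=\delta_J(U)$ be the number of edges leaving $U$. Let $\partial U$ be the set of vertices outside $U$ with a neighbour in $U$. We use the standard inequalities
$$\delta(U\cap U')+\delta(U\cup U')\le\delta(U)+\delta(U'),\qquad \delta(U\setminus U')+\delta(U'\setminus U)\le\delta(U)+\delta(U').$$

A *separation* is a pair $(A,B)$ with $A\cup B=V(J)$ and no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$. If $J$ is subcubic, there is a set $U$ with
$$A\setminus B\subseteq U\subseteq A,\qquad\delta(U)\le|A\cap B|.\tag{1}$$
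To obtain it, add to $A\setminus B$ each vertex of $A\cap B$ that has at least two neighbours in $A\setminus B$.

Weight functions are extended to sets by summation. A function $\pi:V(J)\to\mathbb R_{\ge0}$ is *$\alpha$-well-linked* in $J$ if
$$\delta(U)\ge\alpha\min\{\pi(U),\pi(V(J)\setminus U)\}\quad\text{for all }U.$$
Smaller nonnegative functions inherit this property. A set is $\alpha$-well-linked if its indicator function is. Node-well-linked sets are 1-well-linked.

### Cited results

We use Menger's theorem, the Chernoff bound, the balanced separator property of treewidth, and the fact that the maximum order of a bramble is the treewidth plus one [22]. We also use the following four results.

**Theorem A** (Chekuri and Chuzhoy). *Every graph of treewidth at least $t$, for $t$ large, has a subcubic minor on $O(t^4)$ vertices that contains:*

* *disjoint subgraphs $G_1,G_2$;*
* *sets $T_i$ that are node-well-linked in $G_i$, with $|T_1|=|T_2|\ge t/(\log t)^{O(1)}$;*
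* *$|T_1|$ disjoint $T_1$–$T_2$ paths, internally disjoint from $G_1\cup G_2$.*

This is the degree-three sparsifier [6, Theorem 1.1], followed by the strong path-of-sets theorem [7, Theorem 3.5] with constant length.

**Theorem B** (Gorsky, Stamoulis, Thilikos and Wiederrecht [13]). *A graph with no $K_t$ minor and no $n\times n$ grid minor has treewidth $O(t^2n+t^{2304})$.*

**Theorem C** (the flow–cut theorem [17, 18]). *Consider a multigraph on at most $N$ vertices, with nonnegative edge weights $w$ and nonnegative vertex weights $\pi$ of total $\Pi>0$. Suppose that the edges leaving any set $U$ have weight at least $\beta\min\{\pi(U),\Pi-\pi(U)\}$. Then there is a random path whose ends are independent with distribution $\pi/\Pi$, and which uses each edge $e$ with probability $O(\log N)\,w(e)/(\beta\Pi)$.*

**Theorem D** (Haxell [15]). *Let $(\mathcal H_i)_{i\in E}$ be finitely many families of nonempty sets of size at most $p$. Suppose that, for every nonempty $I\subseteq E$ and every set $R$ with $|R|<2p|I|$, some member of $\bigcup_{i\in I}\mathcal H_i$ avoids $R$. Then one can choose pairwise disjoint sets, one from each $\mathcal H_i$.*

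### Clusters, groups and routers

Throughout, $N$ is a sufficiently large upper bound on the number of vertices, and
$$L=\lceil\log N\rceil,\qquad\Lambda=300L,\qquad c_1=2^{25},\qquad m_0=16c_1L.$$
We also fix $\alpha\in(0,1]$. Its value is chosen in Section 7.

A *cluster* is a pair $(J,\pi)$, where $J$ is a connected subcubic graph on at most $N$ vertices and $\pi:V(J)\to[0,4]$ is $\alpha$-well-linked. Write $\pi(J)$ for the total weight. A set $U$ is *light* if $\pi(U)\le\pi(J)/2$. A light set satisfies $\pi(U)\le\delta(U)/\alpha$.

If $\pi(J)\ge1/\alpha$, we fix a partition of $V(J)$ into connected *groups*, each of weight between $1/\alpha$ and $7/\alpha$, following the grouping technique of [8]. To construct it, root a spanning tree at a leaf and repeatedly cut off a minimal descendant subtree of weight at least $1/\alpha$. Such a subtree weighs at most $2/\alpha+4$. Add the final remainder, of weight less than $1/\alpha$, to an adjacent group.

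A light set $U$ contains at most $\delta(U)$ groups and splits at most $\delta(U)$ groups. Hence
$$\text{a light set $U$ meets at most $2\delta(U)$ groups.}\tag{2}$$

A family of disjoint connected vertex sets, called *blocks*, is *$m$-joined* if there is an edge between any two disjoint subfamilies of $m$ blocks each. A cluster $(J,\pi)$ *has an $m$-router* if $\pi(J)\ge10m/\alpha$ and $J$ has an $m$-joined family of at least $\Lambda m$ blocks such that
$$\text{no light set $U$ with $\delta(U)\le m$ contains more than a quarter of the blocks.}\tag{3}$$

## 3. Linking through a joined family

The next lemma extends a lemma of Robertson and Seymour [20] on clique minors, and its first step follows their contraction argument. Hypergraph matching has been used before to link pairs in expanders, for example in [3].

**Lemma 4.** *Let $J$ be a graph with an $m$-joined family of $n\ge100\ell m$ blocks, where $\ell=\lceil\log m\rceil+1$. Let $Z$ be a set of $t\le m$ vertices. Call a separation $(A,B)$* forward *if $Z\subseteq A$ and more than $n/2$ blocks lie in $B\setminus A$. If every forward separation has order at least $t$, then $Z$ is universal in $J$.*

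*Proof.* We use induction on $|V(J)|$. Enlarge the blocks until they cover every component that they meet. This preserves the hypotheses.

If $(A,B)$ is forward of order at most $m$, then at most $m$ blocks meet $A\cap B$, and fewer than $m$ lie in $A\setminus B$. So all but at most $2m$ blocks lie in $B\setminus A$.

**Step 1: reducing to singleton blocks.** The separation $(Z,V(J))$ is forward of order $t$. Choose a forward separation $(A,B)$ of order $t$ with $W_0=B\setminus A$ minimal. Every vertex of $W_0$ lies in a block, since a component without blocks could be moved into $A\setminus B$.

Suppose that $x\in W_0$ has a neighbour $y$ in its own block. Contract $xy$. Since $x\notin Z$, the vertices of $Z$ stay distinct. If the hypothesis still holds, we are done by induction.

Otherwise, uncontracting gives a forward separation $(A',B')$ of $J$ of order $t$ with $x\in A'\cap B'$. The separation $(A\cap A',B\cup B')$ is forward, so it has order at least $t$. Hence $(A\cup A',B\cap B')$ has order at most $t$. It is forward, because at least $n-4m$ blocks lie in $W_0\cap(B'\setminus A')$. That set omits $x$, contrary to the choice of $W_0$.

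We may therefore assume that every vertex of $W_0$ is itself a block. Then $|W_0|\ge n-2m$, and there is an edge between any two disjoint $m$-subsets of $W_0$.

**Step 2: obtaining expansion.** Put $c=20\ell+2$. Choose a largest $X\subseteq B$ with $|X|\le4m$ and $|\partial X\cap W_0|\le c|X|$.

If $|X|\ge2m$, then $|X\cap W_0|\ge m$, so fewer than $m$ vertices of $W_0$ lie outside $X\cup\partial X$. This gives $n<(4c+7)m<100\ell m$, a contradiction. Thus $|X|<2m$.

Put $W=W_0\setminus(X\cup\partial X)$ and $Z_1=B\setminus(X\cup W)$. Then $|W|\ge n-(2c+4)m>n/2$ and $\partial W\subseteq Z_1$. By the maximality of $X$,
$$|\partial Y\cap W|\ge c|Y|\qquad\text{for all }Y\subseteq Z_1\cup W\text{ with }|Y|\le2m.\tag{4}$$

There are $t$ disjoint $Z$–$Z_1$ paths in $J-W$, since a smaller separator would give a forward separation of order less than $t$. Let $z'\in Z_1$ be the end of the path from $z\in Z$.

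**Step 3: making the connections.** Let $F$ be a graph on $Z$ of maximum degree at most 5. It suffices to join $u'$ to $v'$, for all $uv\in E(F)$, by paths with disjoint interiors in $W$. We apply Theorem D to the nonempty interiors with at most $2\ell$ vertices.

Let $\varnothing\ne I\subseteq E(F)$ and $|R|<4\ell|I|$. Choose a largest $Y\subseteq Z_1\cup W$ with $|Y|\le2m$ and $|(\partial Y\cap W)\setminus R|\le2|Y|$. By (4), $(c-2)|Y|\le|R|$, so $|Y|<|I|/5\le m/2$. Hence some $uv\in I$ has $u',v'\notin Y$.

By the maximality of $Y$, every nonempty $Y'\subseteq(Z_1\cup W)\setminus Y$ with $|Y'|\le m$ has more than $2|Y'|$ neighbours in $W\setminus(R\cup Y\cup Y')$. Thus each of $u',v'$ reaches at least $m$ vertices of $W$ within $\ell$ steps through $W\setminus(R\cup Y)$. The two sets reached intersect or are adjacent. This gives a suitable path whose interior avoids $R$, as Theorem D requires. ∎

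## 4. Clusters with a router

A *blocker* for a connected graph $J$ is an inclusion-monotone map $b:2^{V(J)}\to2^{V(J)}$ with $b(\varnothing)=\varnothing$ and the following property.

> **(∗)** Let $S_1,\dots,S_p$ be nonempty sets of at most 7 vertices each, with $S_i\cap b(\bigcup_{j\ne i}S_j)=\varnothing$ for all $i$. Then every subcubic graph on $\{1,\dots,p\}$ has a model in $J$ whose $i$th branch set contains $S_i$.

Property (∗) is automatic for $p\le1$. So every connected graph has the *trivial blocker*, with $b(S)=V(J)$ for all $S\neq\varnothing$. A router gives a much smaller one.

**Lemma 5.** *If a cluster $(J,\pi)$ has an $m$-router, then $J$ has a blocker $b$ with $\pi(b(S))\le c_1|S|/\alpha$ whenever $|S|\le m/c_1$.*

*Proof.* Since $\pi(J)\ge10m/\alpha$, every set of weight at most $5m/\alpha$ is light. In particular, sets of at most $m$ vertices are light. Also, if $U,U'$ are light and $\delta(U),\delta(U')\le m$, then $U\cup U'$ and $U\cup\partial U$ are light.

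Let $\kappa(X)$ be the minimum of $\delta(U)$ over light sets $U\supseteq X$. When $\kappa(X)\le m$, submodularity shows that the union of two minimizers is a minimizer. Let $\operatorname{cl}(X)$ be the largest minimizer. Every light proper superset of $\operatorname{cl}(X)$ has a strictly larger cut.

The map $\operatorname{cl}$ is monotone. Indeed, if $X\subseteq X'$, then $\delta(\operatorname{cl}X\cap\operatorname{cl}X')\ge\kappa(X)$. Hence $\delta(\operatorname{cl}X\cup\operatorname{cl}X')\le\kappa(X')$, and so $\operatorname{cl}X\subseteq\operatorname{cl}X'$.

For $|S|>m/c_1$, put $b(S)=V(J)$. Otherwise put
$$U_0=\operatorname{cl}(S),\qquad U_{i+1}=\operatorname{cl}(U_i\cup\partial U_i),\qquad b(S)=U_{21}.$$
In a subcubic graph, $\delta(U\cup\partial U)\le2\delta(U)$. Thus $\delta(U_i)\le3\cdot2^i|S|\le m/4$ for $i\le21$. So $b$ is well defined and monotone, $b(\varnothing)=\varnothing$, and the weight bound holds. It remains to prove (∗).

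**Claim.** *If $1\le|S|\le m/c_1$, $|X|\le7$ and $X\cap b(S)=\varnothing$, then $\kappa(S\cup X)=\kappa(S)+\kappa(X)$.*

Put $a_i=\kappa(U_i\cup X)-\delta(U_i)\ge0$. Since $\operatorname{cl}(S\cup X)\supseteq U_0$,
$$a_0=\kappa(S\cup X)-\kappa(S)\le\kappa(X)\le21.$$
Suppose that $i<21$ and $a_i<\kappa(X)$, and let $P=\operatorname{cl}(U_i\cup X)$. There is an edge between $U_i$ and $P\setminus U_i$, since otherwise $P\setminus U_i$ would be a light set containing $X$ with cut size $a_i$. Thus $P\cap U_{i+1}$ properly contains $U_i$, and so $\delta(P\cap U_{i+1})\ge\delta(U_i)+1$. Submodularity gives
$$\delta(P\cup U_{i+1})\le\delta(U_{i+1})+a_i-1.$$
Hence $a_{i+1}\le a_i-1$. If $a_0<\kappa(X)$, iterating gives $a_{21}<0$, which is impossible. This proves the claim.

Now take $S_1,\dots,S_p$ as in (∗), with $p\ge2$, and a subcubic graph $F$ on $\{1,\dots,p\}$. Any $p-1$ of the sets have a union of size at most $m/c_1$. Put $S=\bigcup S_i$. By the claim and the monotonicity of $b$, we have $\kappa(S)=\sum_i\kappa(S_i)$, and this is at most $3|S|\le m$.

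Put $V_i=\operatorname{cl}(S_i)$ and $V_*=\bigcup V_i$. The set $V_*\subseteq\operatorname{cl}(S)$ is light, so
$$\kappa(S)\le\delta(V_*)\le\sum_i\delta(V_i)=\kappa(S).$$
Consequently, an edge leaving some $V_i$ also leaves $V_*$, and leaves no other $V_j$. The $V_i$ are therefore disjoint, since an edge leaving a nonempty intersection would violate this.

No vertex outside $V_*$ has two neighbours in $V_*$, since adding it would decrease the cut. Hence $Z=\partial V_*$ has size $\delta(V_*)\le m$, and it is partitioned into the nonempty sets $Z_i=\partial V_i$.

Let the router have $n$ blocks. By (3), at least $3n/4-m\ge0.7n$ of them avoid $V_*$. We apply Lemma 4 to $Z$ and these blocks in $J-V_*$. There are enough blocks, because $0.7\Lambda\ge100(L+1)$.

Suppose that $(A,B)$ is a forward separation of order less than $|Z|$. Apply (1) to the separation $(A\cup V_*,B)$ of $J$. This gives $U\supseteq V_*$ with $\delta(U)<\kappa(S)$, so $U$ is not light. Its complement is then light and contains more than $0.35n$ blocks, contradicting (3). Thus $Z$ is universal in $J-V_*$.

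Form a graph on $Z$ consisting of a spanning path on each $Z_i$ and one $Z_i$–$Z_j$ edge for each $ij\in E(F)$. Its maximum degree is at most 5, so universality gives a model of it. For each $i$, take the union of $V_i$ with the branch sets of the vertices of $Z_i$. This set is connected, because every component of $J[V_i]$ has a neighbour in $Z_i$. These sets form the required model of $F$. ∎

## 5. Clusters without a router

**Lemma 6.** *There is $\Gamma=L^{O(1)}$, independent of $\alpha$ and at least $10m_0$, with the following property. Let $(J,\pi)$ be a cluster with $\pi(J)\ge1/\alpha$ and no $m_0$-router. Let $Y$ be a set of vertices in distinct groups. Then, for every integer $s\ge1$, the graph $J$ contains $\lfloor|Y|/(\Gamma s)\rfloor$ disjoint $Y$-rooted $s$-grids.*

*Proof.* Put $a=s\lfloor|Y|/(\Gamma s)\rfloor$, and assume $a\ge1$. It suffices to find one $Y$-rooted $a$-grid, since its first $s$ rows split into the required grids.

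By (2), $Y$ is $\frac12$-well-linked in $J$. Let $J'$ be an edge-minimal spanning subgraph in which $Y$ is $\frac12$-well-linked, and write $\delta'=\delta_{J'}$.

**Step 1: large treewidth in $J'$ cannot be cut off from $Y$.** By a deletable-edge argument (compare [7]), we show that
$$\operatorname{tw}(J'[U])\le4\delta'(U)+13|U\cap Y|\qquad\text{for all }U.\tag{5}$$
Deleting a vertex from $U$ lowers the treewidth by at most 1 and raises $\delta'(U)$ by at most 3. We may therefore assume that $U\cap Y=\varnothing$. Put $d=\delta'(U)$, and suppose that $J'[U]$ has a bramble of order at least $4d+2$.

Among the sets $X\subseteq U$ containing a member of the bramble, choose one that minimizes $\delta'(X)$, and then $|X|$. Thus $\delta'(X)\le d$. Since members touch, any member avoiding the ends of the edges leaving $X$ lies inside $X$.

The set $X$ spans an edge $e$. Otherwise it would contain a one-vertex member, and that vertex together with its at most $d$ neighbours would cover the bramble.

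By the minimality of $J'$, the edge $e$ leaves a set $S$ with
$$\delta'(S)=\left\lceil\tfrac12\min\{|Y\cap S|,|Y\setminus S|\}\right\rceil.$$
So $S$ minimizes $\delta'$ among sets having the same intersection with $Y$. Comparing $S$ with $S\setminus U$ shows that at most $d$ edges of $J'[U]$ leave $S$.

Some member of the bramble avoids the ends of these edges and of the edges leaving $X$, since there are at most $4d$ such ends. After replacing $S$ by its complement if necessary, this member lies in $X\setminus S$. As $\delta'(S\setminus X)\ge\delta'(S)$, we get $\delta'(X\setminus S)\le\delta'(X)$. But $X\setminus S$ omits an end of $e$, contradicting the choice of $X$. This proves (5).

**Step 2: finding a grid.** Suppose that $J'$ has a $K_{\Lambda m_0}$ model. If $U$ is light and $\delta_J(U)\le m_0$, then (2) and (5) give $\operatorname{tw}(J'[U])\le30m_0$. So $U$ contains at most $31m_0$ branch sets. Also $\pi(J)\ge|Y|/\alpha\ge10m_0/\alpha$. Thus $(J,\pi)$ has an $m_0$-router, a contradiction.

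Put $t'=\operatorname{tw}(J')+1$. There is a separation $(A,B)$ of $J'$ of order at most $t'$ such that $A\setminus B$ and $B\setminus A$ each contain at most $2|Y|/3$ vertices of $Y$. By (1) and well-linkedness, $t'\ge\frac12(|Y|/3-t')$. Hence $t'\ge|Y|/9\ge\Gamma a/9$.

We have $\Lambda m_0=O(L^2)$. So if $\Gamma$ is a sufficiently large fixed power of $L$, Theorem B gives an $n\times n$ grid model in $J'$ with $n=288a$. We regard its rows and columns as unions of branch sets.

**Step 3: rooting the grid.** Let $Q$ contain one vertex from each diagonal branch set. We claim that $J'$ has $16a$ disjoint $Y$–$Q$ paths.

Otherwise there is a separation $(A,B)$ of order $d<16a$ with $Q\subseteq A$ and $Y\subseteq B$. At least $n-d$ rows and $n-d$ columns avoid $A\cap B$, and they lie in $A\setminus B$. For the set $U$ given by (1), inequality (5) yields $n-d\le\operatorname{tw}(J'[U])\le17d$. This contradicts $n=288a$.

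Initially all rows and columns are unmarked. Repeat the following $8a$ times. Choose an unused path ending in an unmarked row. One exists, because fewer than $8a$ paths have been used and fewer than $8a$ rows are marked. Truncate the path at its first vertex in a branch set whose row or column is unmarked. Then mark both the row and the column of that branch set.

The truncated paths meet only branch sets whose row and column are both marked. After transposing the grid if necessary, at least $4a$ of the paths end in distinct rows. After reflecting it if necessary, $2a$ of those end in its left half. Let $J''$ be the union of these $2a$ paths and the subgraph induced by the left half of the model.

Choose $a$ unmarked rows, and $a$ unmarked columns in the right half. In the left half of each chosen row, choose a vertex adjacent to the right half of that row. Call the set of these vertices $Q'$.

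Any set of fewer than $a$ vertices misses all of the following:

* one of the $2a$ paths together with the left half-row in which it ends;
* a column of the left half;
* the left half of a chosen row.

Such a set does not separate $Y$ from $Q'$ in $J''$. So $J''$ has $a$ disjoint $Y$–$Q'$ paths.

The chosen columns and the right halves of the chosen rows are disjoint from $J''$. They form an $a\times a$ grid model whose first-column branch sets contain the left ends of these half-rows. Adding the $Y$–$Q'$ paths to those branch sets and transposing gives a $Y$-rooted $a$-grid. ∎

## 6. Building a joined family from random routes

Let $V(G)$ be partitioned into connected sets called *cells*. A *route* is a sequence $(x_1,y_1,\dots,x_p,y_p)$ such that $x_i,y_i$ lie in a cell $C_i$, the cells $C_i$ are distinct, and each $y_ix_{i+1}$ is an edge of $G$. We allow $x_i=y_i$.

The vertices $x_i,y_i$ are the *ports* of the route, the edges $y_ix_{i+1}$ are its *links*, and $x_1,y_p$ are its *ends*. The route *visits* the cells $C_i$. It does not specify how to pass through them.

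The next proof samples an embedding in which only incident objects may overlap, in the spirit of [16].

**Lemma 7.** *Let $G$ be a subcubic graph on at most $N$ vertices, partitioned into cells. Let $u:V(G)\to\mathbb R_{\ge0}$, and let $\lambda\ge1$, $D\ge c_1/\alpha$, $M\ge\lambda D$ and $\rho>0$. Assume the following.*

1. *For each cell $C$, either $u(C)\le D$, or there is $\pi_C\ge u|_C$ such that $(G[C],\pi_C)$ is a cluster with an $m_C$-router, where $m_C\ge\max\{m_0,u(C)/M\}$.*
2. *There is a random experiment that draws two independent vertices from a distribution $\sigma$ and then either returns a route with those ends or fails. It fails with probability at most $L^{-5}$. Each vertex $z$ is a port of a returned route with probability at most $u(z)/\rho$.*
3. *$u(V(G))\le L^3\lambda\rho$.*
4. *$V(G)$ is also partitioned into classes, each of $\sigma$-measure at most $D/\rho$.*

*Then, for every positive integer $m\le\rho/(L^{12}M)$, the graph $G$ has an $m$-joined family of $\Lambda m$ blocks. Moreover, the blocks contain representatives that lie in the support of $\sigma$ and in distinct classes.*

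*Proof.* Give each cell with $u(C)\le D$ the trivial blocker $b_C$. Call the other cells *large*, and give them the blockers of Lemma 5. Then
$$u(b_C(S))\le D|S|\tag{6}$$
for all $S\subseteq C$, unless $C$ is large and $|S|>m_C/c_1$.

**The target graph.** There is a graph $H$ with $2\Lambda m$ vertices and $O(m\Lambda^2\log\Lambda)$ edges whose singletons are $m$-joined. Indeed, take a random graph with edge probability $\min\{1,4\ln(2e\Lambda)/m\}$. There are at most $(2e\Lambda)^{2m}$ pairs of disjoint $m$-sets, and each pair has no edge between its sets with probability at most $(2e\Lambda)^{-4m}$. Markov's inequality controls the number of edges.

Replace each vertex $v$ of $H$ by a path on $\max\{1,\deg v\}$ vertices, obtaining a subcubic graph $H'$ that contracts to $H$. Call the vertices and edges of $H'$ *objects*. There are at most $q=L^4m$ objects. Two objects are *related* if they are equal, or if one is an edge and the other is an end of it.

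**Sampling.** For each $v\in V(H')$, draw $y_{v,1},y_{v,2},y_{v,3}$ from $\sigma$, all draws being independent. Assign distinct indices in $\{1,2,3\}$ to the edges at $v$, and write $y_{v,e}$ for the sample assigned to $e$.

Give $v$ two routes, from $y_{v,1}$ to $y_{v,2}$ and from $y_{v,1}$ to $y_{v,3}$. Give each edge $e=vv'$ a route from $y_{v,e}$ to $y_{v',e}$. Given the samples, these routes are drawn independently from the experiment conditioned on their ends. Some draws may fail.

Let $P(o)$ be the set of ports of the routes of an object $o$. Let $S(o)$ be the union of the sets $P(o')$ over all $o'$ unrelated to $o$. Then $P(o)$ and $S(o)$ are independent, because they depend on disjoint sets of random choices. For the same reason, the vertex objects are mutually independent, and so are the edge objects.

Call $o$ *bad* if one of the following happens:

* (a) one of its draws fails;
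* (b) $P(o)$ meets $b_C(S(o)\cap C)$ for some cell $C$;
* (c) $o$ is a vertex $v$, and $y_{v,1}$ shares a class with $y_{v',1}$ for some $v'\ne v$.

Event (a) has probability at most $2L^{-5}$. Event (c) has probability at most $qD/\rho\le L^{-8}$.

For (b), the expected number of objects visiting a large cell $C$ is at most $2q\,u(C)/\rho\le2m_C/L^8$. Each object has at most four ports in $C$. Use the Chernoff bound $\Pr[X\ge a]\le2^{-a}$, valid for $a\ge6\mathbb EX$, separately for vertex objects and edge objects, with $a=m_C/(8c_1)\ge2L$. With probability at least $1-2/N$, every large cell $C$ contains at most $m_C/c_1$ ports in total.

Next, $\mathbb E|S(o)|\le2q\,u(V(G))/\rho\le2qL^3\lambda$. Conditioning on $S(o)$ and using (6) gives
$$\Pr[\text{(b)}]\le\frac2N+\frac{2D}{\rho}\,\mathbb E|S(o)|\le\frac2N+4L^{-5}.$$

Each object is therefore bad with probability at most $L^{-4}$. Fix an outcome with at most $m$ bad objects. By deleting at most $m$ vertices of $H$, and their paths in $H'$, we remove all bad objects. At least $\Lambda m$ vertices of $H$ remain, and they are still $m$-joined. It now suffices to find a model of the remaining part of $H'$ with $y_{v,1}$ in the branch set of each $v$.

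**Constructing the model.** For each remaining vertex $v$ and each cell $C$ visited by its routes, create a *clump* $P(v)\cap C$ owned by $v$. Treat each remaining edge $e=vv'$ as follows.

* If $v$ and $v'$ visit a common cell, request an adjacency between their clumps in one such cell.
* Otherwise, the route of $e$ has a segment through cells $C_i,\dots,C_j$, with $i<j$, such that $v$ visits $C_i$, $v'$ visits $C_j$, and neither visits an intermediate cell. Add the exit port in $C_i$ to the clump of $v$, and the entry port in $C_j$ to the clump of $v'$. In each intermediate cell, the ports of the route form a new clump owned by $e$.

Every clump has at most $4+3=7$ vertices. By construction, if an object contributes to a clump, then all contributions to other clumps in that cell come from objects unrelated to it. No remaining object satisfies (b), and blockers are monotone. Hence the clumps in each cell satisfy the hypothesis of (∗).

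The requests in each cell form a subcubic graph. So the clumps extend, inside their cells, to disjoint connected sets having all requested adjacencies.

The sets owned by a vertex $v$ have a connected union, through the links of its two routes, and this union contains $y_{v,1}$. Each edge $vv'$ is realized by a requested adjacency, by a single link, or by a chain of sets owned by that edge. In the last case, add the chain to the branch set of $v$. This is the required model. ∎

## 7. Proof of Theorem 3

We may assume that $N$ is large. Set
$$h=\left\lceil\sqrt{L/\log L}\right\rceil,\qquad\lambda=(2N)^{1/h},\qquad\beta=\frac1{8L},\qquad\alpha_j=(\beta/2)^j,\qquad\alpha=\alpha_h,$$
$$D=\frac{56\Gamma s}{\alpha},\qquad M_j=\lambda DL^{16j},\qquad K=\frac{L^{14}M_h}{s}.$$
Then $K$ is independent of $s$, and
$$\log K=O(L/h+h\log L)=O(\sqrt{L\log L}).$$
Assume that $r\ge1$ and that (G) fails. We prove (U).

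### The hierarchy

By Theorem C, there is a random path with independent uniform ends in $T$ that uses each edge with probability at most $L^2/k$. Put $k'=k/L^2$, and give each path a weight equal to $k'$ times its probability. View these paths as routes for the partition into singletons.

We shall repeatedly merge cells, shorten routes, and discard some routes. A surviving route keeps its ends and its weight, and acquires no new links.

For the current family of routes, let $w(e)$ be the total weight of routes having $e$ as a link. Let $\eta(x)$ be the total weight of route ends at $x$, counting both ends. Put
$$u(x)=\eta(x)+\sum_{e\ni x}w(e).$$
At all times, $w\le1$, $\eta\le1$, $\eta(V(G))\le k$ and $u\le4$. The routes having $x$ as a port weigh at most $u(x)$. The routes visiting a cell $C$ weigh exactly $u(C)/2$.

At level $j$ we maintain the following conditions.

* **(I1)** Every cell $C$ has a function $\pi_C$ with $u\le\pi_C\le4$ on $C$ that is $\alpha_j$-well-linked in $G[C]$.
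* **(I2)** For every cell $C$, either $u(C)\le D$, or $(G[C],\pi_C)$ has an $m$-router for some $m\ge\max\{m_0,u(C)/M_j\}$.
* **(I3)** $w(E(G))\le2N/\lambda^j$.
* **(I4)** The routes discarded so far weigh at most $jk'/L^6$.

These hold at level 0 with $\pi_C=u|_C$. We stop as soon as $w(E(G))\le\lambda k$. By (I3), this happens at some level $j<h$. Suppose now that $W=w(E(G))>\lambda k$ at level $j$. We construct level $j+1$.

**Step 1: merging cells.** For a union $C$ of old cells and $x\in C$, define
$$\pi'_C(x)=\eta(x)+\sum_{\substack{e\ni x\\ e\text{ leaves }C}}w(e)+\frac1\lambda\sum_{\substack{e\ni x\\ e\subseteq C}}w(e).$$
Thus $u/\lambda\le\pi'_C\le u$ on $C$.

Start with the single part $V(G)$. Whenever a part $C$ can be divided into two nonempty unions of old cells, $U$ and $C\setminus U$, such that the edges between them satisfy
$$w(U,C\setminus U)\le\beta\min\{\pi'_C(U),\pi'_C(C\setminus U)\},$$
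divide it. The final parts are the new cells. They are connected, since otherwise a division of weight zero would remain possible.

Charge each division to the side with fewer vertices, in proportion to $\pi'_C$. A vertex is charged at most $L$ times. Its weight only increases under divisions, so each charge is at most $\beta$ times its final weight. The total weight $W'$ of edges between new cells therefore satisfies
$$W'\le\beta L\,(k+2W'+2W/\lambda).$$
Hence $W'\le k/6+W/(3\lambda)\le W/\lambda$.

**Step 2: new cells are well-linked.** Let $C$ be a new cell, let $U\subseteq C$, and put $d=\delta_{G[C]}(U)$. Suppose that $d_0$ of these $d$ edges lie inside old cells. Let $U^*$ be the union of the old cells that have more than half of their $u$-weight in $U$. By (I1),
$$u(U\mathbin{\triangle}U^*)\le d_0/\alpha_j.\tag{7}$$
An edge between $U^*$ and $C\setminus U^*$ either is one of the other $d-d_0$ cut edges or has an end in $U\mathbin{\triangle}U^*$. Thus $w(U^*,C\setminus U^*)\le d/\alpha_j$. Since $C$ cannot be divided,
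$$\min\{\pi'_C(U),\pi'_C(C\setminus U)\}\le\frac d{\beta\alpha_j}+\frac d{\alpha_j}\le\frac d{\alpha_{j+1}}.$$
So $\pi'_C$ is $\alpha_{j+1}$-well-linked, and $(G[C],\pi'_C)$ is a cluster.

**Step 3: heavy new cells have routers.** Put $\Pi=\pi'_C(C)$ and $m=\lceil\Pi/M_{j+1}\rceil$. Suppose that $m\ge m_0$. Then $\Pi\ge mM_{j+1}/2\ge10m/\alpha$.

Contract the old cells in $G[C]$ and apply Theorem C. This gives a random route through old cells, whose ends are independent with distribution $\sigma=\pi'_C/\Pi$. It uses each link $e$ with probability $O(L^2)w(e)/\Pi$. Hence each vertex $z$ is a port with probability at most $L^3u(z)/\Pi$.

Apply Lemma 7 to $G[C]$ and its old cells, with $\rho=\Pi/L^3$ and $M=M_j$. Take the groups of $(G[C],\pi'_C)$ as the classes. Hypothesis 1 follows from (I1) and (I2), and we have just checked hypothesis 2. Hypothesis 3 holds because $u(C)\le\lambda\Pi$. Hypothesis 4 holds because each group has measure at most $7/(\alpha\Pi)$. Finally,
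$$m\le2\Pi/M_{j+1}\le\rho/(L^{12}M_j).$$
We obtain an $m$-joined family of $\Lambda m$ blocks with representatives in distinct groups. By (2), a light set with cut size at most $m$ contains at most $2m$ of these blocks. Thus the cluster has an $m$-router.

Call a new cell $C$ *good* if its cluster has an $m'$-router for some $m'\ge\max\{m_0,\pi'_C(C)/M_{j+1}\}$. Call it *flat* otherwise. By what we have just proved, a flat cell has $\pi'_C(C)/M_{j+1}<m_0$. Consequently, a flat cell has no $m_0$-router.

**Step 4: updating the routes.** Each route defines a walk in the multigraph obtained by contracting the new cells. Shorten this walk to a path by erasing closed subwalks. This gives a route for the new partition with the same ends.

Update $w$ and $u$, and put $\pi_C=\pi'_C$. All remaining links join distinct new cells, so $u\le\pi_C$ on each $C$. Thus (I1) and (I3) hold at level $j+1$.

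Start with $\mathcal F=\varnothing$. While some flat cell is visited by remaining routes of total weight more than $D/2$, add it to $\mathcal F$ and discard those routes. Afterwards every flat cell has $u(C)\le D$, so (I2) holds. If $\omega$ is the total weight discarded in this step, then
$$|\mathcal F|\le2\omega/D.\tag{8}$$

**Step 5: little weight is discarded.** To establish (I4), we show that $\omega\le k'/L^6$. In this step, $u$ denotes the weights after shortening but before discarding.

Each cell of $\mathcal F$ has $\pi_C(C)>D$, so it is partitioned into groups. Contract each of these groups to a vertex, called a *sink*. By Menger's theorem, for some $p$ there are $p$ disjoint paths from the image of $T$ to the sinks, and a set $X$ of $p$ vertices meeting every such path. We may assume that each of the $p$ paths contains a sink only at its end. We claim that
$$\omega\le14p/\alpha.\tag{9}$$

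Let $G_0=G-\bigcup\mathcal F$. Let $U$ be the set of vertices reachable from $T$ in $G_0-X$. Then $\delta_{G_0}(U)\le3p$. Round $U$ to a union $U^*$ of new cells by majority of $u$-weight. As in (7), $u(U\mathbin{\triangle}U^*)\le3p/\alpha$.

Follow a discarded route from its first end until it first reaches a port in $\bigcup\mathcal F$. Suppose that none of the earlier ports lies in $X$ or in $U\mathbin{\triangle}U^*$. Then all the earlier ports lie in $U$, by induction along the route: the first is in $T$, passing through a cell preserves membership in $U^*$, and passing along a link preserves reachability. So the sink that the route reaches belongs to $X$. This also holds if there are no earlier ports, since that sink then lies in the image of $T$.

Thus every discarded route has a port in $X\cap V(G_0)$, in $U\mathbin{\triangle}U^*$, or in a group whose sink is in $X$. These three sets have $u$-weight at most $4p$, $3p/\alpha$ and $7p/\alpha$, respectively. This proves (9).

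The $p$ paths lift to disjoint paths of $G$ that start in $T$, meet $\bigcup\mathcal F$ only at their last vertices, and end in distinct groups. For $C\in\mathcal F$, let $Y_C$ be the set of their last vertices in $C$. Apply Lemma 6 to each $Y_C$, and extend the first-row branch sets along the paths. By (8) and (9), the number of disjoint $T$-rooted $s$-grids obtained is at least
$$\sum_{C\in\mathcal F}\left\lfloor\frac{|Y_C|}{\Gamma s}\right\rfloor\ge\frac{\alpha\omega}{14\Gamma s}-\frac{2\omega}D=\frac{2\omega}D.$$
If $\omega>k'/L^6$, this exceeds $k/(L^8D)\ge r$, contrary to the failure of (G). Hence (I4) holds, and level $j+1$ is complete.

### The last level

When the construction stops, $u(V(G))\le k+2\lambda k\le L^3\lambda k'$. Draw one of the original random paths and return its current route, or fail if it was discarded. By (I4), the failure probability is at most $h/L^6\le L^{-5}$. Each vertex $z$ is a port with probability at most $u(z)/k'$.

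Apply Lemma 7 with $\rho=k'$, $M=M_h$, singleton classes, and $m=r$. This is allowed because $r\le k/(sK)=k'/(L^{12}M_h)$. We obtain an $r$-joined family of $\Lambda r$ blocks, each meeting $T$.

Let $Z\subseteq T$ with $|Z|\le r$. In any forward separation $(A,B)$, the set $B\setminus A$ contains at least $|Z|$ vertices of $T$. Since $T$ is node-well-linked, $|A\cap B|\ge|Z|$. By Lemma 4, $Z$ is universal. This proves (U). ∎

## 8. Proof of Theorem 1

A *$T$-tile of side $a$* is a model of the $a\times a$ grid in which every boundary branch set meets $T$.

**Lemma 8.** *If $s$ is a power of two, a $T$-rooted $s$-grid contains a $T$-tile of side $a=\max\{1,s/4\}$.*

*Proof.* This is immediate for $a=1$. Otherwise, use coordinates (row, column), and take the square with rows $1,\dots,a$ and columns $2a+1,\dots,3a$. Its top row is already rooted. Extend its other boundary vertices to the first row as follows.

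* For $2\le i\le a$, go left from $(i,2a+1)$ to column $2a+2-i$, and then up.
* For $2\le i\le a$, go right from $(i,3a)$ to column $3a+i-1$, and then up.
* For $2\le j\le a-1$, go down from $(a,2a+j)$ to row $a+j$, left to column $a+1-j$, and then up.

These paths are disjoint, and they meet the square only at their first vertices. ∎

Consider a graph of treewidth at least $t$, and take $G_1,G_2,T_1,T_2$ from Theorem A. Put $k=|T_1|$ and $K=K(N)$, where $N=O(t^4)$. We show that there is a $g\times g$ grid minor whenever
$$k\ge128Kg^2.\tag{10}$$

Let $s<2g$ be the largest power of two for which (G) holds in at least one of $(G_1,T_1)$ and $(G_2,T_2)$. It exists, because (G) is trivial for $s=1$. By symmetry, assume that (G) holds in $G_1$.

If $s\ge g$, then (10) guarantees at least one $s$-grid, and we are done. Otherwise, (G) fails in $G_2$ at scale $2s$. By Theorem 3, every subset of $T_2$ of size at most $k/(2sK)$ is universal in $G_2$.

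Put $a=\max\{1,s/4\}$ and $d=\lceil g/a\rceil\le2g/a$. By (10),
$$d^2\le4ad^2\le\frac{16g^2}a\le\frac{64g^2}s\le\frac k{2sK}.\tag{11}$$
By (G) and Lemma 8, the graph $G_1$ therefore contains $d^2$ disjoint $T_1$-tiles of side $a$. Identify them with the $d^2$ squares of side $a$ that partition the $ad\times ad$ grid.

Choose one vertex of $T_1$ in each boundary branch set of each tile. Extend that branch set along the corresponding $T_1$–$T_2$ path. Let $Z\subseteq T_2$ be the set of ends reached. Then $|Z|\le4ad^2$, so $Z$ is universal in $G_2$ by (11).

The grid edges between different squares define a graph on $Z$ of maximum degree at most 4. Take the model of this graph in $G_2$ given by universality, and add each of its branch sets to the corresponding tile branch set. The result is a model of the $ad\times ad$ grid, and $ad\ge g$.

Finally, for $g\le t\le g^3$ we have $K\le\exp(O(\sqrt{\log g\log\log g}))$ and $k\ge t/(\log g)^{O(1)}$, with absolute implied constants. So, for a suitable absolute constant $C$ and all large $g$, condition (10) holds with
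$$t=\left\lfloor g^2\exp\big(C\sqrt{\log g\log\log g}\big)\right\rfloor.$$
Since $f$ is finite, increasing $C$ covers the remaining values $g\ge4$. ∎

## 9. Proof of Corollary 2

Let $\nu(G)$ be the maximum number of disjoint $H$-models in $G$. Let $\tau(G)$ be the minimum size of a set meeting all of them. Suppose that $\nu(G)<k$.

A subgraph $G'$ with $\nu(G')=\nu$ has no grid minor of side $g\lceil\sqrt{\nu+1}\rceil$. By Theorem 1,
$$\operatorname{tw}(G')+1\le A(\nu+1),$$
where $A=g^2(kg^2)^{o(1)}$ does not depend on $G'$.

We use the standard divide-and-conquer argument (see [5]) to show, by induction on $\nu\ge1$, that $\tau(G')\le2A\nu(1+\log\nu)$. Take an optimal tree decomposition of $G'$. For each edge of the tree, at most one strict side of the corresponding separation contains more than $\nu/2$ disjoint $H$-models. Orient the edge towards that side if it exists. The bag $X$ of a node with no outgoing edge has size at most $2A\nu$, and each component of $G'-X$ has packing number at most $\nu/2$.

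These packing numbers sum to at most $\nu$. Since $H$ is connected, induction gives
$$\tau(G')\le2A\nu+2A\nu\log\nu.$$
Thus $\tau(G)\le(kg^2)^{1+o(1)}$.

For the lower bound, let $H$ be the $g\times g$ grid. The complete graph on $kg^2-1$ vertices has no $k$ disjoint $H$-models, and $(k-1)g^2$ vertices must be deleted from it to destroy all $H$-models. ∎
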